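\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[shortlabels]{enumitem}
\setenumerate[0]{label=(\alph*)}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\lb}{\bar\lambda}
\newcommand{\ed}{\mathsf e_d}
\newcommand{\vd}{\mathsf v_d}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Sharp Rates of Homogenization for F-KPP Equations\\ in Multidimensional Random Media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how fast solutions of the F-KPP equation in a bounded i.i.d.\ medium $\xi$ on $\R^d$, $d\ge2$, approach their limit shape. If the supremum of $\xi$ is less than twice its mean, the rate is algebraic. If the law of $\xi$ has an atom at its supremum, the front reaches $Le$ at time $L\tau(e)+(c(e)+o(1))L(\log L)^{-2/d}$, and we identify $c(e)$. For sparse media with $\sup\xi>2\inf\xi$ this coefficient is positive in every direction, so no algebraic rate holds. Without the atom, convergence can be arbitrarily slow.

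The main ingredient is an extension of the quenched Lyapunov norms to spectral parameters slightly inside the spectrum.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Discussion and previous results}

The F-KPP equation in a medium $\xi:\R^d\to(0,\infty)$,
\begin{equation}\label{KPP}\tag{F-KPP}
u_t=\tfrac12\Delta u+\xi(x)F(u),\qquad (t,x)\in(0,\infty)\times\R^d,
\end{equation}
describes the invasion of the state $0$ by the state $1$. For constant $\xi$, a localized population fills a ball which grows at speed $\sqrt{2\xi}$ \cite{AW}, up to a logarithmic delay \cite{Ga}. For stationary ergodic $\xi$, the ball is replaced by a deterministic convex shape. This is the homogenization theorem for KPP reactions; see \cite{GF} for $d=1$, \cite{LiSo,Zl,ZZ2} for $d\ge2$, and \cite{CP} for branching random walk. These theorems are qualitative. To our knowledge, no rate of convergence has been available for $d\ge2$, even in i.i.d.\ media.

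Three groups of quantitative results come closest. For ignition reactions in $d\le3$ with finite range of dependence, Zhang and Zlato\v s \cite{ZZ1} proved an algebraic rate. For the linear problem at spectral parameters \emph{above} the spectrum, algebraic rates are due to Sznitman \cite{Sz96} and to Armstrong and Cardaliaguet \cite{AC}; for Hamilton--Jacobi equations it is known that convergence can be slow on the flat part of the effective Hamiltonian \cite{ACS}. Finally, in $d=1$, \v Cern\'y and Drewitz \cite{CD} and Drewitz and Schmitz \cite{DS} proved central limit theorems for the front under a velocity condition (VEL), which keeps the relevant parameter above the spectrum. It is shown in \cite{DS} that (VEL) can fail, and that regime is left open there.

Our starting point is the work of Drewitz, Hanigk and Hartung \cite{DHH} on level sets in deterministic one-dimensional media. There a half-line with branching rate $\mu_+\ge2$ acts as a reservoir. The extremal particle waits in it and then crosses a region of rate $1$, and its position is found by summing over the departure time. The factor $2$ in this mechanism goes back to \cite{LaSe,NRRZ}.

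We apply this idea to the rate of homogenization in $d\ge2$, with the rare favorable islands of a random medium as reservoirs. We obtain an algebraic rate when waiting in an island does not pay. When it does pay, the front is delayed by the amount by which the best available island falls short of the top of the spectrum, and we compute this delay.

\subsection{Main results}

\emph{Notation.} Fix $d\ge2$. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the maximum norm. For $z\in\Z^d$ and $A\subset\Z^d$ let $Q_z=z+[-\frac12,\frac12)^d$ and $Q_A=\bigcup_{z\in A}Q_z$. Let $\Box_r=\{z\in\Z^d:\|z\|\le r\}$. The unit ball has volume $\vd$, and $\ed$ is the principal Dirichlet eigenvalue of $-\frac12\Delta$ in it.

The medium is $\xi=\sum_z\omega_z\one_{Q_z}$, where the $\omega_z$ are i.i.d.\ with values in $[\mu_-,\mu_+]$. We assume
\[
0<\mu_-<\mu_+=\operatorname{ess\,sup}\omega_0,\qquad p:=\PP(\omega_0=\mu_+)<1,
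\]
and put $m=\EE\omega_0$. The nonlinearity $F\in C^1([0,1])$ vanishes at $0$ and $1$, is positive in between, and satisfies $v-Mv^2\le F(v)\le v$ for some $M\ge1$.

For $\emptyset\ne A\subset\Z^d$ let $u^A$ be the mild solution of \eqref{KPP} with initial condition $\one_{Q_A}$. Fix $\varepsilon\in(0,\frac12)$. The front passes $x$ between the times
\[
T^A_-(x)=\inf\{t\ge0:u^A(t,x)\ge\varepsilon\}\ \le\ T^A_+(x)=\sup\{t\ge0:u^A(t,x)\le1-\varepsilon\},
\]
where $\sup\emptyset=0$. We omit the superscript when $A=\{0\}$.

For $\lambda>\mu_+$ there is a deterministic norm $\alpha_\lambda$, the \emph{Lyapunov norm}, such that almost surely
\begin{equation}\label{lyap}
-\log\big\langle\one_{Q_0},(\lambda-\tfrac12\Delta-\xi)^{-1}\one_{Q_z}\big\rangle=\alpha_\lambda(z)+o(|z|).
\end{equation}
This is classical (cf.\ \cite{Sz98}) and also follows from Section~\ref{sec3}. With $\alpha_{\mu_+}=\lim_{\lambda\downarrow\mu_+}\alpha_\lambda$, set
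\[
\tau(x)=\sup_{\lambda\ge\mu_+}\frac{\alpha_\lambda(x)}\lambda,\qquad \tau(x,A)=\min_{w\in A}\tau(x-w).
\]
The limit shape is the unit ball of the norm $\tau$. In Proposition~\ref{limit} we construct a finite, deterministic left derivative $\beta(x)$ of $\lambda\mapsto\alpha_\lambda(x)$ at $\mu_+$, as a limit of finite-volume difference quotients. For unit vectors $e$ put
\begin{equation}\label{kappa}
\kappa(e)=\frac{\big(\alpha_{\mu_+}(e)-\mu_+\beta(e)\big)^+}{\mu_+^2},\qquad c_*=\ed\Big(\frac{\vd\log(1/p)}d\Big)^{2/d},
\end{equation}
with $c_*=\infty$ if $p=0$. Our first result gives the second-order term of the arrival time.

\begin{theorem}\label{thm1}
Let $p>0$. Almost surely, for every unit vector $e$,
\[
T_\pm(Le)=L\tau(e)+\big(c_*\kappa(e)+o(1)\big)\frac{L}{(\log L)^{2/d}}\qquad\text{as }L\to\infty .
\]
\end{theorem}

The second result gives rates which are uniform in the direction and in the initial set.

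\begin{theorem}\label{thm2}
Almost surely the following hold for all large $L$, uniformly in $A$ and $x$ with $|x|\le L$ and $\tau(x,A)\le L$.
\begin{enumerate}
\item $\tau(x,A)-L^{1/2}(\log L)^{15}\le T^A_-(x)\le T^A_+(x)\le\tau(x,A)+o(L)$.
\item If $p>0$, then $T^A_+(x)\le\tau(x,A)+CL(\log L)^{-2/d}$ for a deterministic $C$.
\item If $\tau(e)>\alpha_{\mu_+}(e)/\mu_+$ for all unit vectors $e$, then
\[
T^A_+(x)\le\tau(x,A)+L^{2/3}(\log L)^{15}.
\]
The hypothesis holds whenever $\mu_+<2m$, and in particular whenever $\mu_+\le2\mu_-$.
\end{enumerate}
\end{theorem}

The third result shows that the rate in (b) and the factor $2$ in (c) cannot be improved, and that there is no general rate for the $o(L)$ in (a).

\begin{theorem}\label{thm3}
Let $\mu_+>2\mu_-$.
\begin{enumerate}
\item There is $p_0=p_0(d,\mu_-,\mu_+)>0$ with the following property. If $p>0$ and $\PP(\omega_0>\mu_-)\le p_0$, then $\inf_e\kappa(e)>0$, and there are $c,C>0$ such that almost surely, for all large $|x|$,
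\[
c|x|(\log|x|)^{-2/d}\le T_\pm(x)-\tau(x)\le C|x|(\log|x|)^{-2/d}.
\]
\item For every function $\vartheta$ decreasing to $0$ there is a law of $\omega_0$ such that almost surely $T_-(x)\ge\tau(x)+\vartheta(|x|)|x|$ for all large $|x|$.
\end{enumerate}
\end{theorem}

\begin{remark}
Thus the checkerboard with values $\mu_-$ and $\mu_+$ homogenizes at an algebraic rate for every $p\in(0,1)$ if and only if $\mu_+\le2\mu_-$. The proof of Theorem~\ref{thm2}(c) also applies to $T_+(Le)$ in any single direction with $\tau(e)>\alpha_{\mu_+}(e)/\mu_+$. We do not claim that the exponents $1/2$ and $2/3$ are optimal, or that $\beta$ equals the right derivative of $\alpha_\lambda$ at $\mu_+$.
\end{remark}

\subsection{Connections to branching Brownian motion}

For $F(v)=v(1-v)$, McKean's representation identifies $u^{\{0\}}(t,x)$ with the probability that a binary branching Brownian motion with rate $\xi$, started at $x$, has a particle in $Q_0$ at time $t$. This suggests the following picture, which serves only as motivation.

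Suppose that near $x$ there is a reservoir in which the population grows at rate $\lambda$. As in \cite{DHH}, sum over the time at which a particle departs. The sum is a Laplace transform, and the expected number of arrivals at time $t$ is about $e^{\lambda t-\alpha_\lambda(x)}$. So arrivals begin at time $\alpha_\lambda(x)/\lambda$. The best reservoirs within distance $L$ are balls on which $\xi=\mu_+$, and their growth rate is about $\mu_+-c_*(\log L)^{-2/d}$. A formal expansion of $\alpha_\lambda/\lambda$ at $\mu_+$ gives Theorem~\ref{thm1}.

There are two obstacles. First, this value of $\lambda$ lies inside the spectrum, so $\alpha_\lambda$ is not defined. We work in truncated media and show that changing the truncation causes errors which remain summable after division by $\mu_+-\lambda$. Second, a large expected number of particles does not imply that $u$ is large. We therefore select the durations of many short steps so that the linearization stays valid along the whole route.

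\subsection{Overview of the remainder of the article}

Section~\ref{sec2} contains deterministic estimates for Green functions. In Section~\ref{sec3} we construct Lyapunov norms for truncated media and expand them at $\mu_+$. Section~\ref{sec4} transfers this to \eqref{KPP} and proves the theorems. The appendices contain auxiliary results.

Constants $c,C$ may change from line to line. In Section~\ref{sec2} and in Proposition~\ref{approx} they depend only on $d$ and $\mu_\pm$.

\section{Bounding the Green function in a fixed medium}\label{sec2}
\subsection{Results}

Let $\zeta:\R^d\to[\mu_-,\mu_+]$ be measurable, and let
\[
P^\zeta_sf(x)=E_x\big[e^{\int_0^s\zeta(B_t)\,dt}f(B_s)\big]
\]
be the semigroup of $\frac12\Delta+\zeta$. The top $\Lambda(\zeta)\in[\mu_-,\mu_+]$ of the $L^2$-spectrum of this operator is increasing and convex in $\zeta$. Put $\lb=10\mu_+$, and assume throughout this section that
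\begin{equation}\label{margin}
\eta\in(0,1],\qquad\Lambda(\zeta)+\eta\le\lambda\le\lb .
\end{equation}
For $y,w\in\Z^d$ define
\[
h_w=\int_0^\infty e^{-\lambda s}P_s^\zeta\one_{Q_w}\,ds,\qquad g(y,w)=\int_{Q_y}h_w,\qquad a(y,w)=-\log g(y,w).
\]
We write $a_\lambda$ or $a^\zeta_\lambda$ when needed. The function $g$ is symmetric, and $(\lambda-\frac12\Delta-\zeta)h_w=\one_{Q_w}$. By \eqref{margin},
\[
\cQ(f):=\int\tfrac12|\nabla f|^2+(\lambda-\zeta)f^2\ \ge\ \eta\|f\|_2^2,\qquad f\in H^1(\R^d).
\]
In particular $\|h_w\|_2\le1/\eta$ and $g\le1/\eta$.

\begin{lemma}\label{green}
The following hold for $y,z,w\in\Z^d$.
\begin{enumerate}
\item $|\nabla\log h_w|\le C$ on $\R^d$, and $h_w\ge c$ on $Q_w$.
\item $\sqrt\eta\,|y-w|-C\log(2/\eta)\le a(y,w)\le C(1+|y-w|)$.
\item $g(y,z)g(z,w)\le C\eta^{-1}g(y,w)$.
\item If $\ell\ge1$ is an integer and $\|y-w\|>\ell$, there is $y'\in\Z^d$ with $\|y'-y\|=\ell$ and
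\[
a(y,y')+a(y',w)\le a(y,w)+C\log(2\ell).
\]
\item If $\zeta'$ also satisfies \eqref{margin} and $\zeta'=\zeta$ on the ball $B(y,\rho)$, then its function $g'$ satisfies $|g(y,w)-g'(y,w)|\le C\eta^{-2}e^{-\sqrt\eta\rho}$.
\item $a(y,w)$ is jointly concave in $(\lambda,\zeta)$, and $0\le\partial_\lambda a(y,w)\le C\eta^{-2}(1+|y-w|)$. Its derivatives $-\pi_z$ with respect to $\zeta$ in the directions $\one_{Q_z}$ satisfy
\[
\sum_z\pi_z^2\le C\eta^{-3}(1+|y-w|).
\]
\end{enumerate}
\end{lemma}

The next lemma is responsible for the factor $2$ in Theorem~\ref{thm2}(c). For regular potentials, inequalities of this type for the limiting norms follow from the variational formula of Schroeder and Rue\ss; see \cite{Ru}. We give a direct proof.

\begin{lemma}\label{pyth}
Let $\mu_+<\lambda<\lambda+s\le\lb$, $0<s'<s$ and $\varphi\in[0,\pi/2]$. There is $C'$, independent of $\zeta,y,w$, such that
\[
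a_{\lambda+s}(y,w)\ge a_\lambda(y,w)\cos\varphi+\sqrt{2s'}\,|y-w|\sin\varphi-C'.
\]
\end{lemma}

\subsection{Proof of Lemmas~\ref{green} and \ref{pyth}}

We use Agmon's estimate \cite{Ag}. Let $\Phi$ be Lipschitz and $\theta>0$. If $\cQ(f)\ge\int(\frac12|\nabla\Phi|^2+\theta)f^2$ for all $f\in H^1$, then
\begin{equation}\label{agmon}
\|e^\Phi h_w\|_2\le\theta^{-1}\|e^\Phi\one_{Q_w}\|_2 .
\end{equation}
Indeed, for bounded $\Phi$, testing the equation for $h_w$ with $e^{2\Phi}h_w$ gives
\[
\cQ(e^\Phi h_w)-\tfrac12\int|\nabla\Phi|^2e^{2\Phi}h_w^2=\int_{Q_w}e^{2\Phi}h_w,
\]
and the Cauchy--Schwarz inequality applies. For general $\Phi$, truncate at $\pm N$ and let $N\to\infty$.

\begin{proof}[Proof of Lemma~\ref{green}]
(a) Comparison with the heat semigroup shows that $h_w>0$ everywhere and $h_w\ge c$ on $Q_w$. Hence $\frac12\Delta h_w+qh_w=0$, where $q=\zeta-\lambda+\one_{Q_w}/h_w$ satisfies $|q|\le C$. Harnack's inequality and interior gradient estimates give $|\nabla h_w|\le Ch_w$. In particular, $h_w$ is comparable to $g(y,w)$ on $Q_y$.

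(b) The upper bound follows from (a). For the lower bound use \eqref{agmon} with $\Phi=\sqrt\eta\,|\cdot-w|$ and $\theta=\eta/2$, which gives
\begin{equation}\label{CT}
\|e^{\sqrt\eta|\cdot-w|}h_w\|_2\le C/\eta .
\end{equation}

(c) On $Q_z$ we have $h_z\le C/\eta$ and $g(z,w)\le Ch_w$. So $f=g(z,w)h_z-C\eta^{-1}h_w$ is nonpositive on $Q_z$ if $C$ is large. Testing the equation for $f$ with $f^+$ gives $\cQ(f^+)\le0$. Hence $f\le0$ everywhere, and we integrate over $Q_y$.

(d) Let $\Sigma=\{z\in\Z^d:\|z-y\|=\ell\}$ and $U=Q_{y+\Box_{\ell-1}}$. By (a), the function $f=h_w-C\sum_{z\in\Sigma}g(z,w)h_z$ is nonpositive on $Q_\Sigma$ if $C$ is large. Thus $f^+\one_U\in H^1$. Since $f$ solves the homogeneous equation in $U$, we get $\cQ(f^+\one_U)=0$, so $f\le0$ on $U$. Integration over $Q_y$ yields $g(y,w)\le C\sum_{z\in\Sigma}g(y,z)g(z,w)$. Let $y'$ give the largest term.

(e) By the resolvent identity, $g(y,w)-g'(y,w)=\int(\zeta-\zeta')h_yh'_w$. Apply \eqref{CT} to $h_y$, and use $\|h'_w\|_2\le1/\eta$.

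(f) Concavity follows from H\"older's inequality in the Feynman--Kac formula. The resolvent identity gives $\pi_z=g(y,w)^{-1}\int_{Q_z}h_yh_w$ and $\partial_\lambda a=\sum_z\pi_z$. By (a) and (c), $0\le\pi_z\le C/\eta$. By concavity and (b),
\[
\partial_\lambda a\le\frac2\eta\big(a_\lambda-a_{\lambda-\eta/2}\big)\le C\eta^{-2}(1+|y-w|).
\]
Multiplying these two bounds gives the last claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{pyth}]
Let $h_y,h_w,\cQ$ refer to the parameter $\lambda$. For $h\in\{h_y,h_w\}$ and $f\in C_c^\infty$, testing the equation for $h$ with $f^2/h$ gives
\[
\cQ(f)\ge\tfrac12\int|\nabla f-f\nabla\log h|^2 .
\]
Average the two inequalities. With $\Psi=\frac12\log(h_y/h_w)$ this gives $\cQ(f)\ge\frac12\int|\nabla\Psi|^2f^2$, which extends to $f\in H^1$. By Lemma~\ref{green}(a), $\Psi$ is Lipschitz and $\Psi(y)-\Psi(w)\ge a_\lambda(y,w)-C$.

Put $\Phi=\Psi\cos\varphi+\sqrt{2s'}\,|\cdot-w|\sin\varphi$. Then $|\nabla\Phi|^2\le|\nabla\Psi|^2+2s'$. So \eqref{agmon} applies at the parameter $\lambda+s$ with $\theta=s-s'$. It gives $a_{\lambda+s}(y,w)\ge\Phi(y)-\Phi(w)-C'$.
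\end{proof}

\section{Lyapunov norms in a truncated medium}\label{sec3}
\subsection{Results}

For large real $r$ put
\[
R=re^{\sqrt{\log r}},\qquad\eta_r=(\log r)^{-4},\qquad s_r=(\log r)^{-3},\qquad\gamma_r=r^{-1/2}(\log r)^{14}.
\]
Let $\xi_r$ equal $\xi$ on $Q_{\Box_{2R}}$ and $\mu_-$ elsewhere. Define
\[
\Lambda_r=\Lambda(\xi_r),\qquad\Lambda^*_r=\min\{\lambda:\PP(\Lambda_r\le\lambda)\ge\tfrac34\},\qquad I_r=[\Lambda_r^*+\eta_r,\lb].
\]
Both $\Lambda_r$ and $\Lambda^*_r$ are nondecreasing in $r$. Lemma~\ref{lifshitz} shows that for each $c<c_*$, almost surely,
\begin{equation}\label{gap}
\Lambda_r\vee\Lambda_r^*\le\mu_+-c(\log r)^{-2/d}\qquad\text{for all large }r.
\end{equation}
So $I_r$ contains parameters below $\mu_+$. We approximate $a^{\xi_r}_\lambda$ by a deterministic norm on all of $I_r$.

\begin{proposition}\label{approx}
For $r\ge r_0(d,\mu_\pm)$ there are deterministic norms $\alpha^r_\lambda\le C|\cdot|$, $\lambda\in I_r$, which are nondecreasing and concave in $\lambda$, and an event $\cE_r$ with $\PP(\cE_r)\ge1-r^{-2}$, such that the following holds on $\cE_r$. For all $\lambda\in I_r$ with $\lambda\ge\Lambda_r+\eta_r$ and all $y,w\in\Box_r$,
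\[
\big|a^{\xi_r}_\lambda(y,w)-\alpha^r_\lambda(w-y)\big|\le(\log r)^{13}\sqrt{1+|w-y|}.
\]
\end{proposition}

For $s>0$ with $\mu_+-s\in I_r$, and for $\lambda_1\in I_r$, set
\[
\beta^r(s,x)=\frac{\alpha^r_{\mu_+}(x)-\alpha^r_{\mu_+-s}(x)}s,\qquad
\tau^r(\lambda_1,x)=\max_{\lambda_1\le\lambda\le\lb}\frac{\alpha^r_\lambda(x)}\lambda .
\]
By monotonicity and concavity, $\beta^r(s,x)$ is nonnegative and nondecreasing in $s$.

\begin{proposition}\label{limit}
There is $r_1$ such that $\mu_+-s_r\in I_r$ for $r\ge r_1$ and the following hold. Among laws with $\PP(\omega_0>\mu_-)\le\frac12$, one can choose $r_1$ depending only on $d$ and $\mu_\pm$.
\begin{enumerate}
\item For $r\ge r_1$ and $\mu_+\le\lambda\le\lambda'\le\lb$ we have $|\alpha^r_\lambda(x)-\alpha_\lambda(x)|\le\gamma_r|x|$ and
\begin{equation}\label{norms}
\alpha_\lambda(x)^2\le2(\lambda-m)|x|^2,\qquad\alpha_{\lambda'}(x)^2\ge\alpha_\lambda(x)^2+2(\lambda'-\lambda)|x|^2 .
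\end{equation}
The supremum defining $\tau$ is attained in $[\mu_+,\lb]$, and
\[
|x|/\sqrt{2\mu_+}\le\alpha_{2\mu_+}(x)/(2\mu_+)\le\tau(x)\le|x|/\sqrt{2\mu_-}.
\]
\item For $r'\ge r\ge r_1$ we have $\beta^{r'}(s_{r'},x)\le\beta^r(s_r,x)+r^{-1/3}|x|$. Consequently
\[
\beta(x):=\lim_{r\to\infty}\beta^r(s_r,x)
\]
exists and is finite. If $\kappa(e)>0$, then $\tau(e)=\alpha_{\mu_+}(e)/\mu_+$.
\item Suppose that $s=s(r)$ satisfies, for some $\delta>0$,
\begin{equation}\label{sadm}
s\to0,\qquad s/s_r\to\infty,\qquad\Lambda^*_r\le\mu_+-(1+\delta)s\quad\text{for large }r.
\end{equation}
Put $\rho=\exp(s^{-1/3})$. Then $|\beta^r(s,x)-\beta^\rho(s_\rho,x)|\le\rho^{-1/3}|x|$ for large $r$ and all $x$. For each unit vector $e$,
\begin{equation}\label{expansion}
\tau^r(\mu_+-s,e)=\tau(e)+s\kappa(e)+o(s).
\end{equation}
\end{enumerate}
\end{proposition}

The finiteness of $\beta$ is a counterpart of Sznitman's bound on crossing velocities \cite{Sz95}, which was proved using lattice animals.

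\subsection{Proof of Proposition~\ref{approx}}

We combine convex concentration with a variant of Alexander's method for subadditive functions \cite{Al}. Write $\eta=\eta_r$ and $D(z)=(\log r)^8\sqrt{1+\|z\|}$.

\medskip\noindent\emph{Step 1: concentration.}
For $y\in\Box_R$ let $\xi^y$ equal $\xi$ on $Q_{y+\Box_R}$ and $\mu_-$ elsewhere. These media are translates of each other in law, and $\xi^y\le\xi_r$. For $\lambda\in I_r$ and $z\in\Box_{2r}$ put
\[
\bar a_\lambda(z)=\EE\big[a_\lambda^{\xi^0}(0,z)\,\big|\,\Lambda(\xi^0)\le\Lambda^*_r\big].
\]
The conditioning event has probability at least $\frac34$. The function $\bar a_\lambda(z)$ is even in $z$, and nondecreasing and concave in $\lambda$.

Fix $\lambda$ and $z$. The set $G=\{\Lambda(\xi^0)\le\lambda-\eta\}\subset[\mu_-,\mu_+]^{\Box_R}$ is convex and contains the conditioning event. By Lemma~\ref{green}(f), the function $f=-a^{\xi^0}_\lambda(0,z)$ is convex and $K$-Lipschitz on $G$, where $K=C(\log r)^6\sqrt{1+\|z\|}$. Hence
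\[
\tilde f(\omega)=\inf_{\omega'\in G}\big(f(\omega')+K|\omega-\omega'|\big)
\]
is a convex $K$-Lipschitz extension of $f$. By Lemma~\ref{talagrand}, its median is within $CK$ of $-\bar a_\lambda(z)$, and
\[
\PP\big(G\cap\{|a^{\xi^0}_\lambda(0,z)-\bar a_\lambda(z)|>K\log r\}\big)\le Ce^{-c(\log r)^2}.
\]
The same bound holds for $a^{\xi^y}_\lambda(y,y+z)$. Let $\cE_r$ be the event that none of these exceptional events occurs for $y\in\Box_R$, $z\in\Box_{2r}$ and $\lambda\in I_r\cap(\lb-r^{-2}\Z)$. A union bound gives $\PP(\cE_r)\ge1-r^{-2}$.

Rounding $\lambda$ up to this grid changes $a$ and $\bar a$ by at most $1$, by Lemma~\ref{green}(f). Replacing $\xi^y$ by $\xi_r$ changes $a(y,y+z)$ by at most $1$, by Lemma~\ref{green}(b) and (e), because $\sqrt\eta R/r\to\infty$. Put $b_\lambda(z)=\bar a_\lambda(z)+2D(z)$. On $\cE_r$, for all $\lambda\in I_r$ with $\lambda\ge\Lambda_r+\eta$, we obtain
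\begin{equation}\label{conc}
D(z)\le b_\lambda(z)-a^{\xi_r}_\lambda(y,y+z)\le3D(z),\qquad y\in\Box_R,\ z\in\Box_{2r}.
\end{equation}

\medskip\noindent\emph{Step 2: the norm.}
By Lemma~\ref{green}(b), $\sqrt\eta\,|z|\le b_\lambda(z)\le C\|z\|+3D(z)$. Define
\begin{equation}\label{LP}
\alpha^r_\lambda(x)=\min\Big\{\sum_{z\in\Box_{2r}}c_zb_\lambda(z):\ c_z\ge0,\ \sum_zc_zz=x\Big\}.
\end{equation}
This is a norm in $x$. As a minimum of nondecreasing concave functions of $\lambda$, it is nondecreasing and concave in $\lambda$. Coordinate steps of length $\lfloor r\rfloor$ show that $\alpha^r_\lambda\le C|\cdot|$.

We now drop $r$ and $\lambda$ from the notation and put $\Gamma=b-\alpha\ge0$. By \eqref{conc}, it remains to prove the deterministic bound
\begin{equation}\label{Gamma}
\Gamma(x)\le C(\log r)^{12}\sqrt{1+\|x\|},\qquad x\in\Box_{2r}.
\end{equation}
To do so, fix a configuration in the nonempty event $\cE_r\cap\{\Lambda_r\le\Lambda^*_r\}$. For it, \eqref{conc} holds for every $\lambda\in I_r$.

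\medskip\noindent\emph{Step 3: short steps suffice.}
Let $\ell\ge(\log r)^9$ be an integer and $z\in\Box_{2r}\setminus\Box_\ell$. Starting from $y_0=0$, apply Lemma~\ref{green}(d) with target $z$ as long as $\|y_i-z\|>\ell$. After $n$ applications,
\[
\sum_{i=1}^na(y_{i-1},y_i)+a(y_n,z)\le a(0,z)+Cn\log(2\ell),\qquad\|y_i-y_{i-1}\|=\ell .
\]
Lemma~\ref{green}(b) forces $n\le C\|z\|/(\sqrt\eta\,\ell)\le Cb(z)/(\eta\ell)$. So the procedure stops, and all $y_i$ lie in $\Box_R$. By \eqref{conc}, we have written $z$ as a sum of steps $z_i\in\Box_\ell$ with
\[
\sum_ib(z_i)\le b(z)+Cn(\log r)^8\sqrt\ell\le b(z)\big(1+C(\log r)^{12}\ell^{-1/2}\big).
\]
Hence the minimum \eqref{LP} restricted to $z\in\Box_\ell$, which we call $\alpha^{[\ell]}$, satisfies
\begin{equation}\label{short}
\alpha^{[\ell]}(x)\le\alpha(x)+C(\log r)^{12}\ell^{-1/2}|x| .
\end{equation}

\medskip\noindent\emph{Step 4: induction on $\|x\|$.}
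If $\|x\|<(\log r)^{10}$, then \eqref{Gamma} follows from $\Gamma\le b$. Otherwise take $\ell=\lfloor\|x\|/(2d)\rfloor$. The linear program for $\alpha^{[\ell]}(x)$ has an optimal solution $x=\sum_{j=1}^dc_jz_j$ with at most $d$ nonzero coefficients. The remainder $x'=x-\sum_j\lfloor c_j\rfloor z_j\in\Z^d$ satisfies
\[
\|x'\|\le\|x\|/2,\qquad\alpha(x')\le\sum_j(c_j-\lfloor c_j\rfloor)b(z_j).
\]
Walk from $0$ to $x$ using $\lfloor c_j\rfloor$ steps $z_j$ for each $j$, followed by $x'$. The walk has length at most $Cr/\sqrt\eta$, so it stays in $\Box_R$. Apply Lemma~\ref{green}(c) along the walk. Each error $\log(C/\eta)$ is absorbed by the lower bound in \eqref{conc}, so
\[
b(x)-3D(x)\le a(0,x)\le\sum_j\lfloor c_j\rfloor b(z_j)+b(x')\le\alpha^{[\ell]}(x)+\Gamma(x').
\]
With \eqref{short} this gives $\Gamma(x)\le\Gamma(x')+C(\log r)^{12}\sqrt{\|x\|}$. Iterating and summing the geometric series proves \eqref{Gamma}.\qed

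\subsection{Proof of Proposition~\ref{limit}}

By \eqref{gap}, $\mu_+-s_r\in I_r$ for large $r$. A law with $\PP(\omega_0>\mu_-)\le\frac12$ is stochastically dominated by the uniform law on $\{\mu_-,\mu_+\}$, so the same threshold works for all such laws. The law plays no other role in the choice of $r_1$.

Let $r\le r'\le r^2$ and $\lambda\in I_r\cap I_{r'}$. The event
\[
\cE_r\cap\cE_{r'}\cap\{\Lambda_r\le\Lambda^*_r\}\cap\{\Lambda_{r'}\le\Lambda^*_{r'}\}
\]
has positive probability. On it, Lemma~\ref{green}(b) and (e) give $|a_\lambda^{\xi_r}(0,z)-a_\lambda^{\xi_{r'}}(0,z)|\le1$ for $z\in\Box_r$. Apply Proposition~\ref{approx} at both scales with $\|z\|=\lfloor r\rfloor$. Since the norms are Lipschitz and homogeneous, we get
\[
|\alpha_\lambda^r(x)-\alpha_\lambda^{r'}(x)|\le Cr^{-1/2}(\log r)^{13}|x|,\qquad x\in\R^d.
\]
For arbitrary $r'\ge r\ge r_1$, sum this bound along the scales $r^{2^k}\wedge r'$. This gives
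\begin{equation}\label{scales}
|\alpha_\lambda^r(x)-\alpha_\lambda^{r'}(x)|\le\gamma_r|x|\qquad\text{if }\lambda\in I_{r''}\text{ for all }r''\in[r,r'].
\end{equation}

\medskip\noindent\emph{Proof of (a).}
By \eqref{scales}, $\alpha^r_\lambda$ converges uniformly in $\lambda\in[\mu_+,\lb]$, at rate $\gamma_r$. The limit is therefore continuous and concave in $\lambda$. For $\lambda>\mu_+$, Proposition~\ref{approx}, Lemma~\ref{green}(e) and the Borel--Cantelli lemma show that the limit satisfies \eqref{lyap}. So it equals $\alpha_\lambda$ on $[\mu_+,\lb]$.

For a constant medium $\mu<\lambda$, the explicit Green function gives
\begin{equation}\label{const}
a^\mu_\lambda(0,z)=\sqrt{2(\lambda-\mu)}\,|z|+O(\log(2+|z|)),
\end{equation}
locally uniformly in $\lambda-\mu>0$. For $\lambda>\mu_+$, Jensen's inequality gives $\EE a^\xi_\lambda(0,z)\le a^m_\lambda(0,z)$. Since $a^\xi_\lambda(0,z)/|z|$ is bounded for $z\ne0$, the first inequality in \eqref{norms} follows. The second follows from Lemma~\ref{pyth} by letting $s'\uparrow s$ and optimizing in $\varphi$. Both extend to $\lambda=\mu_+$ by continuity.

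In particular, $\alpha_{2\mu_+}(x)\ge\sqrt{2\mu_+}\,|x|$. Comparison with the constant medium $\mu_-$ gives $\alpha_\lambda(x)\le\sqrt{2(\lambda-\mu_-)}\,|x|$ for all $\lambda\ge\mu_+$. These two bounds imply the assertions about $\tau$.

\medskip\noindent\emph{Proof of (b).}
Let $r\le r'\le r^2$, so that $s_r/8\le s_{r'}\le s_r$. The comparison of the two scales and monotonicity in $s$ give
\[
\beta^{r'}(s_{r'},x)\le\beta^r(s_{r'},x)+2\gamma_r|x|/s_{r'}\le\beta^r(s_r,x)+16\gamma_r|x|/s_r .
\]
Summing along the scales $r^{2^k}\wedge r'$ proves the stated inequality for all $r'\ge r$. It implies $\limsup_r\beta^r(s_r,x)\le\liminf_r\beta^r(s_r,x)<\infty$.

Concavity of $\alpha^r_\lambda$ gives, in the limit, $\alpha_\lambda\le\alpha_{\mu_+}+(\lambda-\mu_+)\beta$ on $[\mu_+,\lb]$. If $\kappa(e)>0$, then $\beta(e)<\alpha_{\mu_+}(e)/\mu_+$, and hence $\alpha_\lambda(e)/\lambda\le\alpha_{\mu_+}(e)/\mu_+$.

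\medskip\noindent\emph{Proof of (c).}
We have $s_\rho=s$, $\rho\le r$ and $\rho\to\infty$. For $r''\in[\rho,r]$ and large $r$,
\[
\Lambda^*_{r''}+\eta_{r''}\le\Lambda^*_r+\eta_\rho\le\mu_+-(1+\delta)s+s^{4/3}\le\mu_+-s .
\]
So \eqref{scales} gives $|\beta^r(s,x)-\beta^\rho(s_\rho,x)|\le2\gamma_\rho|x|/s_\rho\le\rho^{-1/3}|x|$.

By (b) and monotonicity, $\beta^r(\sigma,e)\to\beta(e)$ uniformly in $\sigma\in[s_r,s]$. For $\sigma<s_r$ we have $\sigma\beta^r(\sigma,e)=O(s_r)=o(s)$. Hence, uniformly in $\sigma\in[0,s]$,
\[
\frac{\alpha^r_{\mu_+-\sigma}(e)}{\mu_+-\sigma}=\frac{\alpha_{\mu_+}(e)}{\mu_+}+\sigma\,\frac{\alpha_{\mu_+}(e)-\mu_+\beta(e)}{\mu_+^2}+o(s).
\]
Maximizing over $\sigma$ and using (a) on $[\mu_+,\lb]$ yields
\[
\tau^r(\mu_+-s,e)=\max\big\{\tau(e),\ \alpha_{\mu_+}(e)/\mu_++s\kappa(e)\big\}+o(s).
\]
By the last assertion of (b), this is \eqref{expansion}.\qed

\section{Transfer from the truncated medium to the F-KPP equation}\label{sec4}

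In this section $r$ is a large integer, and constants may also depend on $F$, $\varepsilon$ and the law. We call $\lambda_1$ \emph{admissible} if $\cE_r$ occurs and
\[
(\Lambda_r\vee\Lambda^*_r)+\eta_r\le\lambda_1\le\mu_+ .
\]
We write $[x]$ for the site with $x\in Q_{[x]}$.

\subsection{Lower bound for $T_-$}

\begin{lemma}\label{lower}
If $\lambda_1$ is admissible and $\|x\|\le r/2$, then for every $A$,
\[
T^A_-(x)\ge\min\Big\{\frac r{5\sqrt{\mu_+}},\ \min_{w\in A\cap\Box_r}\tau^r(\lambda_1,x-w)-r^{1/2}(\log r)^{14}\Big\}.
\]
\end{lemma}

\begin{proof}
Let $t$ be smaller than the right-hand side. Since $F(v)\le v$, we have $u^A(t,x)\le P^\xi_t\one_{Q_A}(x)$. Paths which leave $Q_{\Box_r}$ contribute at most $2d\,e^{\mu_+t-r^2/(9t)}\le Ce^{-cr}$. The other paths contribute at most $\sum_{w\in A\cap\Box_r}P_t^{\xi_r}\one_{Q_w}(x)$.

For each $w$ choose $\lambda$ attaining $\tau^r(\lambda_1,x-w)$, and form $h_w$ with this $\lambda$ and the medium $\xi_r$. Then $\one_{Q_w}\le Ch_w$ and $P^{\xi_r}_th_w\le e^{\lambda t}h_w$. By Lemma~\ref{green}(a) and Proposition~\ref{approx},
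\[
P^{\xi_r}_t\one_{Q_w}(x)\le\exp\big\{\lambda t-\alpha^r_\lambda(x-w)+Cr^{1/2}(\log r)^{13}\big\}\le e^{-\sqrt r}.
\]
There are at most $Cr^d$ terms, so $u^A(t,x)<\varepsilon$.
\end{proof}

\subsection{Upper bound for $T_+$}

A ball $B(y,\rho)$ with $y\in\Z^d$ and $\rho\ge1$ is a \emph{$\lambda_0$-island} if $\xi\ge\lambda_0+\ed\rho^{-2}$ on it. Time is reversed when passing from particles to the equation, so the solution first travels and then grows in an island near the target.

\begin{lemma}\label{upper}
Let $\lambda_1$ be admissible, $\mu_-/2\le\lambda_0\le\lambda_1$ and $w,y\in\Box_r$. Suppose that $B(y,\rho)$ is a $\lambda_0$-island, and put
\[
\cT=\max\big\{\tau^r(\lambda_1,y-w),\ \alpha^r_{\lambda_1}(y-w)/\lambda_0\big\}.
\]
Then for all $x\in\R^d$ and all $A\ni w$,
\[
T^A_+(x)\le\cT+C\big(|x-y|+\rho+r^{2/3}(\log r)^{14}\big).
\]
\end{lemma}

\begin{proof}
Write $u=u^A$ and put
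\[
n=\lceil r^{1/3}\rceil,\quad y_i=\big[w+\tfrac in(y-w)\big],\quad\theta=\frac{\cT}n+r^{1/3}(\log r)^{14},\quad S=r^{2/3}(\log r)^5 .
\]
Then $y_i\in\Box_r$, $|y_i-y_{i-1}|\le Cr^{2/3}$ and $2\le\theta\le S$. For $1\le i\le n$ define the continuous function
\[
k_i(s)=\log\min_{\overline{Q}_{y_i}}P^\xi_s\one_{Q_{y_{i-1}}}-M,\qquad s\in[1,S].
\]

\emph{Step 1: linearization.} For $H\ge\mu_+S$ and $s\in[1,S]$,
\begin{equation}\label{step}
u(t,\cdot)\ge e^{-H}\text{ on }Q_{y_{i-1}}\quad\Longrightarrow\quad u(t+s,\cdot)\ge e^{-H+k_i(s)}\text{ on }Q_{y_i}.
\end{equation}
Indeed, the solution $v$ started from $e^{-H}\one_{Q_{y_{i-1}}}$ is at most $e^{-H+\mu_+\sigma}$ at time $\sigma$. It solves a linear equation with potential $\xi F(v)/v\ge\xi-M\mu_+e^{-H+\mu_+\sigma}$. The integral of the subtracted term over $[0,S]$ is at most $M$. The Feynman--Kac formula and the comparison principle give \eqref{step}.

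\emph{Step 2: available durations.} We claim that for each $i$ and each $\lambda\in[\lambda_0,\lb]$ there is $s\in[1,S]$ with
\begin{equation}\label{move}
k_i(s)\ge\lambda(s-\theta).
\end{equation}
First let $\lambda\ge\lambda_1$. In the medium $\xi_r$ we have
\[
g:=g(y_{i-1},y_i)=\int_0^\infty e^{-\lambda\sigma}\big\langle\one_{Q_{y_i}},P^{\xi_r}_\sigma\one_{Q_{y_{i-1}}}\big\rangle\,d\sigma\ge e^{-Cr^{2/3}}.
\]
The integrand is at most $e^{-\eta_r\sigma}$, and $\eta_rS=r^{2/3}\log r$. So the integrand is at least $g/(2S)$ at some $\sigma\le S-1$. One further unit of time turns the integral over $Q_{y_i}$ into a pointwise bound on $\overline Q_{y_i}$, at the cost of a constant factor. With $s=\sigma+1$, the inequality $\xi\ge\xi_r$ and Proposition~\ref{approx} give
\begin{equation}\label{move2}
k_i(s)\ge\lambda s-\alpha^r_\lambda(y-w)/n-Cr^{1/3}(\log r)^{13}.
\end{equation}
Since $\alpha^r_\lambda(y-w)\le\lambda\cT$, this implies \eqref{move}. For $\lambda\in[\lambda_0,\lambda_1)$, use \eqref{move2} at $\lambda_1$, together with $\lambda_1s\ge\lambda s$ and $\alpha^r_{\lambda_1}(y-w)\le\lambda\cT$.

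For $\lambda=\lb$ we may take $s=\theta/2$ in \eqref{move}. Indeed, Proposition~\ref{limit}(a) gives $\cT\ge|y-w|/(2\sqrt{\mu_+})$. So points of consecutive cubes are at distance at most $2\sqrt{\mu_+}\,\theta$, and the heat kernel gives
\[
k_i(\theta/2)\ge-4\mu_+\theta-\tfrac d2\log(\pi\theta)-M\ge-\lb\theta/2 .
\]

\emph{Step 3: choice of the durations.} Fix $i$. Let $J^-$ be the set of $\lambda\in[\lambda_0,\lb]$ for which \eqref{move} holds with some $s\le\theta$, and define $J^+$ likewise with $s\ge\theta$. These sets are closed, they cover the interval, and $\lb\in J^-$. By connectedness, either $\lambda_0\in J^-$ or $J^-\cap J^+\ne\emptyset$.

In the first case call $i$ \emph{fast}, put $\lambda^{(i)}=\lambda_0$, and choose a corresponding duration $t_i\le\theta$. Otherwise choose $\lambda^{(i)}\in J^-\cap J^+$ and corresponding durations $t_i^-\le\theta\le t_i^+$. The two vectors $(t_i^\pm-\theta)(1,\lambda^{(i)})\in\R^2$ have length at most $CS$, and $0$ lies on the segment between them. By Lemma~\ref{balance} we can choose $t_i\in\{t_i^-,t_i^+\}$ so that the sum of the chosen vectors over any interval of indices has length at most $CS$.

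Put $W=\sum_{i\text{ fast}}(\theta-t_i)\ge0$. Then
\begin{equation}\label{sums}
\sum_{i=1}^nt_i\le n\theta-W+CS,\qquad\max_{1\le j\le n}\sum_{i=j}^n\lambda^{(i)}(\theta-t_i)\le\lambda_0W+CS .
\end{equation}
Define $H_0=0$ and $H_i=(H_{i-1}\vee\mu_+S)+\lambda^{(i)}(\theta-t_i)$. By \eqref{step}, \eqref{move} and induction, $u\ge e^{-H_i}$ on $Q_{y_i}$ at time $t_1+\dots+t_i$. By \eqref{sums}, $H_n\le H:=\lambda_0W+CS$. So $u\ge e^{-H}$ on $Q_y$ at a time which is at most $n\theta-W+CS$.

\emph{Step 4: growth in the island.} After a further time $\rho$, the heat kernel gives $u\ge e^{-H-C\rho}$ on $B(y,\rho)$. We take $C$ so large that this number is at most $\lambda_0/(M\mu_+)\le1$. Let $\phi$ be the principal Dirichlet eigenfunction of $-\frac12\Delta$ in $B(y,\rho)$, with maximum $1$. Let
\[
q'=\lambda_0q-M\mu_+q^2,\qquad q(0)=e^{-H-C\rho}.
\]
By the island property, $q(t)\phi(x)$ is a subsolution of \eqref{KPP} in the ball. Also $1/q(t)\le e^{-\lambda_0t}/q(0)+M\mu_+/\lambda_0$, so $q\ge c$ at time $(H+C\rho)/\lambda_0$. This waiting time is at most $W+C(S+\rho)$, so the two terms $W$ cancel. We conclude that $u\ge c$ on $B(y,\frac12)$ at a time which is at most $n\theta+C(S+\rho)$.

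Finally we compare with the constant medium $\mu_-$. By \cite{AW}, a nonzero solution in that medium tends to $1$ uniformly on $\{|x|\le c't\}$ for each $c'<\sqrt{2\mu_-}$. So $u(\cdot,x)$ stays above $1-\varepsilon$ after a further time $C(1+|x-y|)$. Since $n\theta\le\cT+Cr^{2/3}(\log r)^{14}$, the lemma follows.
\end{proof}

\subsection{Proof of Theorems~\ref{thm1}, \ref{thm2} and \ref{thm3}}

Throughout, $r=\lceil KL\rceil$, where $K$ is a large constant depending only on $\mu_\pm$. By Proposition~\ref{limit}(a), we can choose $K$ so that the relevant sources and targets lie in $\{\|\cdot\|\le r/2\}$, and so that $r/(5\sqrt{\mu_+})$ exceeds the lower bounds claimed below. Almost surely, $\cE_r$ occurs for all large $r$. We apply \eqref{gap} and Lemma~\ref{islands} only for rational parameters, so a single null set suffices.

\begin{proof}[Proof of Theorem~\ref{thm1}]
Fix $0<c<c_*<c'$. Put $s=c(\log r)^{-2/d}$, $\lambda_1=\mu_+-s$ and $\lambda_0=\mu_+-c'(\log r)^{-2/d}$. By \eqref{gap}, $s$ satisfies \eqref{sadm}, and $\lambda_1$ is admissible for large $r$. Lemma~\ref{lower} and \eqref{expansion} give
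\[
T_-(Le)\ge L\tau(e)+(c\kappa(e)+o(1))L(\log L)^{-2/d}.
\]
By Lemma~\ref{islands}(b), there is a $\lambda_0$-island of radius at most $\log r$ whose center is within $r^\nu$ of $Le$, where $\nu<1$. Lemma~\ref{upper} with $w=0$ gives
\begin{align*}
T_+(Le)&\le\frac{\lambda_1}{\lambda_0}\,\tau^r(\lambda_1,Le)+Cr^\nu+Cr^{2/3}(\log r)^{14}\\
&\le L\tau(e)+\big(c\kappa(e)+C(c'-c)+o(1)\big)L(\log L)^{-2/d}.
\end{align*}
Let $c$ and $c'$ tend to $c_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
By \eqref{gap}, $\lambda_1=\mu_+$ is admissible for large $r$. By Proposition~\ref{limit}(a), $|\tau^r(\mu_+,z)-\tau(z)|\le C\gamma_r|z|$. So the lower bound in (a) follows from Lemma~\ref{lower}.

Let $w\in A$ attain $\tau(x,A)$. For $\lambda_0$ and $\nu$ as in Lemma~\ref{islands}, Lemma~\ref{upper} gives
\begin{equation}\label{final}
T^A_+(x)\le\max\big\{\tau(x-w),\ \alpha_{\mu_+}(x-w)/\lambda_0\big\}+Cr^\nu+Cr^{2/3}(\log r)^{14}.
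\end{equation}
Recall that $\alpha_{\mu_+}\le\mu_+\tau$. Taking $\lambda_0=\mu_+-\delta$ with $\delta$ arbitrarily small completes (a). Taking $\lambda_0=\mu_+-c'(\log r)^{-2/d}$ with $c'>c_*$ gives (b). Under the hypothesis of (c), compactness gives a small $\delta>0$ with $\alpha_{\mu_+}/(\mu_+-\delta)\le\tau$. Then \eqref{final} with $\lambda_0=\mu_+-\delta$ and $\nu=\frac12$ proves the bound in (c).

It remains to verify that hypothesis when $\mu_+<2m$. Put $X=\alpha_{\mu_+}(e)^2$. By \eqref{norms},
\[
X(2m+\mu_+)\le2(\mu_+-m)(2m+\mu_+)=2\mu_+^2+2m(\mu_+-2m)<2\mu_+^2 .
\]
Multiply by $2m-\mu_+>0$ and use \eqref{norms} again to obtain
\[
\tau(e)^2\ge\frac{\alpha_{2m}(e)^2}{(2m)^2}\ge\frac{X+2(2m-\mu_+)}{(2m)^2}>\frac X{\mu_+^2}.
\]
Finally, $m>\mu_-$, so $\mu_+\le2\mu_-$ implies $\mu_+<2m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Put $k=\sqrt{2(\mu_+-\mu_-)}$ and define $c_1$ by
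\[
3c_1=k-\mu_+/k=(\mu_+-2\mu_-)/k>0 .
\]
Let $r_2\ge r_1$ be a large number, to be fixed in terms of $d$ and $\mu_\pm$. Choose $p_0\le\frac12$ so small that $\PP(\omega_0>\mu_-)\le p_0$ implies $\PP(\xi_{r_2}\equiv\mu_-)\ge\frac34$. For such a law, $\cE_{r_2}$ contains a configuration with $\xi_{r_2}\equiv\mu_-$. Proposition~\ref{approx} and \eqref{const} then give
\[
\big|\alpha^{r_2}_\lambda(e)-\sqrt{2(\lambda-\mu_-)}\big|\le\gamma_{r_2},\qquad\lambda\in[\mu_+-s_{r_2},\mu_+],\ |e|=1 .
\]
Hence $\alpha_{\mu_+}(e)=k+o(1)$ and $\beta^{r_2}(s_{r_2},e)=1/k+o(1)$ as $r_2\to\infty$, uniformly in $e$ and in the law. By Proposition~\ref{limit}(b), we can fix $r_2$, and with it $p_0$, so that
\begin{equation}\label{strict}
\alpha_{\mu_+}(e)-\mu_+\beta^\rho(s_\rho,e)\ge2c_1\qquad\text{for all }\rho\ge r_2,\ |e|=1 .
\end{equation}
In particular, $\kappa\ge2c_1/\mu_+^2$ and $\tau=\alpha_{\mu_+}/\mu_+$.

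Suppose now that $s=s(r)$ satisfies \eqref{sadm} and that, almost surely, $\mu_+-s$ is admissible for large $r$. By \eqref{strict} and Proposition~\ref{limit}(a) and (c), for large $r$ and uniformly in $e$,
\[
\tau^r(\mu_+-s,e)\ge\frac{\alpha^r_{\mu_+}(e)-s\beta^r(s,e)}{\mu_+-s}\ge\tau(e)+\frac{c_1s}{\mu_+^2}.
\]
Lemma~\ref{lower} with $L=|x|$ then gives, almost surely,
\begin{equation}\label{slow}
T_-(x)\ge\tau(x)+c\,s(r)|x|\qquad\text{for all large }|x| .
\end{equation}
For (a), take $s=\frac12c_*(\log r)^{-2/d}$ and combine \eqref{slow} with Theorem~\ref{thm2}(b).

For (b), take $s(r)=\max\{\vartheta(r/(2K))^{1/2},1/\log r\}$. Let the law of $\omega_0$ put mass $2^{-j}$ at $\mu_+-2s(j)$ for each integer $j\ge j_0$, and the remaining mass at $\mu_-$. For large $j_0$ this law satisfies our assumptions, and $\PP(\omega_0>\mu_-)\le p_0$. Moreover,
\[
\PP\big(\Lambda_r>\mu_+-2s(r)\big)\le|\Box_{2R}|\,2^{-r},
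\]
which is summable in $r$. So \eqref{slow} applies. Finally, $c\,s(r)\ge c\,\vartheta(|x|)^{1/2}\ge\vartheta(|x|)$ for large $|x|$.
\end{proof}

\appendix
\section{Concentration and balancing lemmas}

\begin{lemma}[Talagrand \cite{Ta}]\label{talagrand}
Let $X$ have independent coordinates in $[\mu_-,\mu_+]$. If $f$ is convex and $K$-Lipschitz for the Euclidean norm, then for all $t>0$,
\[
\PP\big(|f(X)-\operatorname{med}f(X)|\ge t\big)\le4e^{-ct^2/K^2},
\]
where $c>0$ depends only on $\mu_+-\mu_-$.
\end{lemma}

The next lemma is a special case of a theorem of B\'ar\'any and Grinberg \cite{BG}. We include its short proof.

\begin{lemma}\label{balance}
Let $V_1,\dots,V_n\subset\R^2$ each consist of at most two vectors of length at most $S$, and suppose that $0\in\operatorname{conv}V_i$ for all $i$. Then there are $v_i\in V_i$ with $|v_1+\dots+v_k|\le4S$ for all $k$.
\end{lemma}

\begin{proof}
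At stage $k$ we maintain points $v_i^k\in\operatorname{conv}V_i$, $i\le k$, with sum zero, at most two of which are not in $V_i$. A point which lies in $V_i$ is never moved again. To pass to stage $k+1$, add the point $0\in\operatorname{conv}V_{k+1}$. If three points are now interior to their segments, the directions of these segments are linearly dependent. We move the points along the segments, keeping the sum fixed, until one reaches an endpoint.

After stage $n$, move the remaining points to arbitrary endpoints, and call the result $(v_i)$. Then $\sum_{i\le k}v_i=\sum_{i\le k}(v_i-v_i^k)$ has at most two nonzero terms, each of length at most $2S$.
\end{proof}

\section{Lifshitz islands}

The next two lemmas are classical in nature; see \cite{DV,Sz98}. We prove them in the form needed here.

\begin{lemma}\label{lifshitz}
For $0<c<c_*$ there is $\theta>0$ such that $\PP\big(\Lambda_r>\mu_+-c(\log r)^{-2/d}\big)\le r^{-\theta}$ for large $r$. Consequently, \eqref{gap} holds.
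\end{lemma}

\begin{proof}
Put $s=c(\log r)^{-2/d}$ and $V=\mu_+-\xi$. Since $c<c_*$, we can choose $q\in(p,1)$ with
\begin{equation}\label{qchoice}
\vd(\ed/c)^{d/2}\log(1/q)>d .
\end{equation}
Choose $v_0>0$ with $\PP(\mu_+-\omega_0<v_0)\le q$, and let $\delta>0$ be small.

Take $\chi\in C_c^\infty((-1,1)^d)$ with $\sum_{j\in\Z^d}\chi(\cdot-j)^2=1$, and put $\chi_j=\chi(\cdot/N-j)$ with $N=C_\delta s^{-1/2}$. If $C_\delta$ is large, then $\sum_j\frac12\|\nabla(\chi_jf)\|_2^2\le\frac12\|\nabla f\|_2^2+\delta s\|f\|_2^2$ for all $f\in H^1$. Suppose that $\Lambda_r>\mu_+-s$. Then for one of the cubes $U=N(j+(-1,1)^d)$ there is $f\in H^1_0(U)$ with
\[
\|f\|_2=1,\qquad\int\tfrac12|\nabla f|^2+Vf^2\le\int\tfrac12|\nabla f|^2+(\mu_+-\xi_r)f^2\le(1+\delta)s .
\]
This cube must meet $Q_{\Box_{2R}}$, so there are at most $r^{d+o(1)}$ candidates for it.

Partition space into cubic blocks of $n^d$ unit cubes, where $n=\lceil s^{-1/4}\rceil$. Call a block \emph{rich} if $V\ge v_0$ on fewer than $\delta n^d$ of its unit cubes. Blocks are rich independently, each with probability at most
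\[
\binom{n^d}{\lfloor\delta n^d\rfloor}q^{(1-\delta)n^d}\le q^{(1-\delta')n^d},
\]
where $\delta'\to0$ as $\delta\to0$. On any other block, Poincar\'e's inequality gives $\int f^2\le C\int(n^2|\nabla f|^2+Vf^2)$, with $C$ depending on $\delta$ and $v_0$. So the integral of $f^2$ outside the rich blocks is $O(s^{1/2})$.

Let $k$ be the number of rich blocks meeting $U$, and put $f_1=(|f|-s^{1/8}|U|^{-1/2})^+$. Then $\|f_1\|_2\ge1-s^{1/8}$, and Chebyshev's inequality gives $|\{f_1>0\}|\le kn^d+O(s^{1/4}|U|)$. By the Faber--Krahn inequality,
\[
(1+\delta)s\ge\tfrac12\int|\nabla f_1|^2\ge\ed\Big(\frac{\vd}{kn^d+o(s^{-d/2})}\Big)^{2/d}(1-s^{1/8})^2 .
\]
Hence $kn^d\ge(1+2\delta)^{-d/2}\vd(\ed/c)^{d/2}\log r$ for large $r$.

Only $O(s^{-d/4})=o(\log r)$ blocks meet $U$, so there are $r^{o(1)}$ possible sets of rich blocks. The probability in question is therefore at most
\[
r^{d+o(1)}\exp\big\{-(1-\delta')(1+2\delta)^{-d/2}\vd(\ed/c)^{d/2}\log(1/q)\log r\big\}.
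\]
By \eqref{qchoice}, this is at most $r^{-\theta}$ for some $\theta>0$ if $\delta$ is small.

The bound on $\Lambda_r^*$ in \eqref{gap} follows directly. For $\Lambda_r$, apply the Borel--Cantelli lemma along $r=2^j$ with a slightly larger $c$, and use monotonicity in $r$.
\end{proof}

\begin{lemma}\label{islands}
Almost surely, for all large integers $r$, every $x$ with $\|x\|\le r/2$ is within distance $r^\nu$ of the center of a $\lambda_0$-island of radius at most $\log r$, in each of the following cases:
\begin{enumerate}
\item $\lambda_0=\mu_+-\delta$ with fixed $\delta\in(0,\mu_+/2)$, and $\nu=\frac12$;
\item $p>0$, $\lambda_0=\mu_+-c'(\log r)^{-2/d}$ with $c'>c_*$, and $(c_*/c')^{d/2}<\nu<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (a) take $\rho=1\vee(2\ed/\delta)^{1/2}$. A given ball of this radius is an island with a fixed positive probability, because $\PP(\omega_0\ge\mu_+-\delta/2)>0$.

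In case (b) take $\rho=(\ed/c')^{1/2}(\log r)^{1/d}$. A given ball is an island if $\xi=\mu_+$ on the $(1+o(1))\vd\rho^d$ unit cubes which meet it. This has probability $r^{-d(c_*/c')^{d/2}+o(1)}$.

In both cases, within distance $r^\nu/2$ of a given site there are $r^{d\nu-o(1)}$ candidate balls which meet disjoint sets of unit cubes. The probability that none of them is an island is at most $\exp(-r^\theta)$ for some $\theta>0$. A union bound over $\Box_r$ and the Borel--Cantelli lemma finish the proof.
\end{proof}

\end{document}
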